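\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\DeclareMathOperator*{\Res}{Res}

\title{Semisimple Generalized Frobenius Manifolds\\ at Large Genus and Instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The free energies of a semisimple generalized Frobenius manifold form a formal series in the genus, whose divergence is expected to be governed by instantons. We prove an asymptotic formula, valid to all orders, which expresses the genus $g$ correlators through residues of a single vertex operator. It holds for the topological recursion on every convergent local spectral curve with simple, regular ramification. For every semisimple generalized Frobenius manifold it gives the complete large genus expansion of the loop amplitudes near the canonical coordinates. It gives the complete large genus expansion of the free energies whenever a simple critical point of the action is the first obstruction to enlarging the local charts, in particular near every generic point of gradient catastrophe. This establishes the one-instanton formula predicted by matrix models in that range. As an example we prove Zograf's conjecture on Weil--Petersson volumes, including the value $1/\sqrt{\pi}$ of its constant.
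\end{abstract}

\noindent\textbf{Keywords.} Generalized Frobenius manifold; Topological recursion; Large genus asymptotics; Instanton; Weil--Petersson volume

\section{Introduction}

Dubrovin's theory of Frobenius manifolds \cite{Dub} aims at recovering a two-dimensional topological field theory from its genus zero part. In the semisimple case the free energies $F_g$ of all genera are determined by the loop equation of Dubrovin and Zhang \cite{DZ}, and they are given by Givental's formula \cite{Giv}, which Teleman \cite{Tel} proved for cohomological field theories. Liu, Qu and Zhang \cite{LQZ} extended the loop equation to generalized Frobenius manifolds, whose unity need not be flat; its unique solvability in the semisimple case is shown in \cite{LQWZ}. Givental's formula is also equivalent to the topological recursion of Eynard and Orantin \cite{EO} on a local spectral curve \cite{DOSS,Eyn,Mil}.

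All these constructions produce a formal series $\sum\ve^{2g-2}F_g$. To know what theory such a series describes at finite $\ve$, one first has to know how it diverges. Physicists have a precise answer. Shenker \cite{She} argued that $F_g$ grows like $(2g)!$. David \cite{Dav} traced this growth, in matrix models, to the tunnelling of one eigenvalue to a critical point of its effective action $S$. Mari\~no, Schiappa and Weiss \cite{MSW} turned this into the prediction
\begin{equation}\label{intro}
F_g\sim A^{2-2g}\Bigl(C_0\,\Gamma\bigl(2g-\tfrac52\bigr)+C_1\,\Gamma\bigl(2g-\tfrac72\bigr)+\cdots\Bigr),
\end{equation}
where $A$ is a critical value of $S$ and the $C_l$ are computed from the spectral curve. A formulation to all orders in terms of the topological recursion is given in \cite{EGGLS}.

The rigorous results known to us are of two kinds. For general spectral curves there is the factorial upper bound of Borot, Eynard and Giacchetto \cite{BEG}. Sharp asymptotics are known in special cases. These include the Painlev\'e I equation \cite{Kap}, the intersection numbers of $\psi$-classes, treated by Aggarwal \cite{Agg}, and the Airy, Bessel and $r$-Airy curves, treated by Eynard, Garcia-Failde, Giacchetto, Gregori and Lewa\'nski \cite{EGGGL}. For the Weil--Petersson volumes Zograf \cite{Zog} conjectured that
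\begin{equation}\label{zograf}
\mathrm{Vol}_{g,n}=\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt{\pi g}}\Bigl(1+O(1/g)\Bigr),\qquad g\to\infty .
\end{equation}
Mirzakhani and Zograf \cite{MZ} proved this with an undetermined constant in place of $1/\sqrt\pi$. The derivations of the constant that we know \cite{SSS,EGGLS} assume the instanton picture. For the opposite regime, of fixed genus and large degree, see the recent work \cite{GTX} on the projective plane.

In this paper we prove a large genus formula for an arbitrary convergent local spectral curve (Theorem \ref{main}). No Lax pair, differential equation or positivity is assumed. The formula has two consequences. First, for every semisimple generalized Frobenius manifold, it gives the full asymptotic expansion of the loop amplitudes $\omega_{g,n}$ at points near the canonical coordinates (Theorem \ref{pole}). Second, it proves \eqref{intro} to all orders, with explicit coefficients, when the sublevel sets of $|S|$ reach a simple critical point before they meet a singularity of the data (Theorem \ref{saddle}). We check this condition for the Weil--Petersson volumes, which proves \eqref{zograf}, and near every generic point of gradient catastrophe of a semisimple generalized Frobenius manifold.

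The proof starts from the coordinates in which each local action is exactly cubic. There the partition function is a Gaussian average of a product of Witten--Kontsevich tau functions, as in \cite{KO,DOSS,Eyn}. We expand the latter in Schur functions, using the formula of Zhou \cite{Zhou} and Balogh--Yang \cite{BY}. The idea of reading large genus behavior from the divergence of the Airy series is taken from \cite{EGGGL}. The new step is an estimate showing that after the Gaussian average only Young diagrams with one large hook contribute. The sum of these contributions is then identified with a vertex operator.

In Sect.\,2 we attach a local spectral curve to a semisimple generalized Frobenius manifold, and in Sect.\,3 we state the main formula. Sect.\,4 concerns the Witten--Kontsevich tau function, and Sect.\,5 contains the proof. In Sect.\,6 we evaluate the formula at poles and at saddle points. Sect.\,7 treats the two examples, and Sect.\,8 describes what remains open.

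\section{Generalized Frobenius manifolds and local spectral curves}

\begin{defn}
A \emph{local spectral curve} consists of odd holomorphic germs $S_1(z),\dots,S_N(z)$ at $z=0$, each with a zero of order exactly three, and of holomorphic germs $V_{ij}(z,w)=V_{ji}(w,z)$ at $(0,0)$ which vanish for $zw=0$. We call $S_i$ the \emph{actions}.
\end{defn}

On the disjoint union of the $N$ charts consider the bidifferential
\[
\omega_{0,2}=B,\qquad B_{ij}(z,w)=\frac{\delta_{ij}\,dz\,dw}{(z-w)^2}+d_zd_wV_{ij}(z,w).
\]
The topological recursion \cite{EO} with $\omega_{0,1}=-\frac12dS$ defines the \emph{loop amplitudes}
\begin{multline}\label{TR}
\omega_{g,n+1}(z_0,z_I)=-\sum_{i=1}^N\Res_{z=0}\frac{\int_{-z}^zB(z_0,\cdot)}{2\,dS_i(z)}\Bigl(\omega_{g-1,n+2}(z,-z,z_I)\\
+\sum_{h,\;J\subset I}\omega_{h,|J|+1}(z,z_J)\,\omega_{g-h,n-|J|+1}(-z,z_{I\setminus J})\Bigr),
\end{multline}
where $z$ lies in the $i$-th chart and terms containing $\omega_{0,1}$ are omitted. For $N$-tuples $\varphi_a=(\varphi_{a,1},\dots,\varphi_{a,N})$ of holomorphic germs and $2g-2+n>0$, $n\ge1$, put
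\[
\la\varphi_1,\dots,\varphi_n\ra_g=\Res_{z_1}\cdots\Res_{z_n}\varphi_1(z_1)\cdots\varphi_n(z_n)\,\omega_{g,n}(z_1,\dots,z_n),
\]
each residue being summed over the $N$ origins. The dilaton equation reads
\begin{equation}\label{dilaton}
\la S,\varphi_1,\dots,\varphi_n\ra_g=2(2g-2+n)\la\varphi_1,\dots,\varphi_n\ra_g .
\end{equation}
For $n=0$ and $g\ge2$ it is the definition of the free energy $F_g=\la\ \ra_g$. We collect the correlators in
\[
W(\xi)=\sum_{n\ge1,\ 2g-2+n>0}\frac{\ve^{2g-2+n}}{n!}\la\xi,\dots,\xi\ra_g,\qquad \xi_i(z)=\sum_{k\ge1}\xi_{i,k}z^k .
\]

Write
\begin{equation}\label{coeffs}
S_i=-2\sum_{k\ge1}t_{i,k}\frac{z^{2k+1}}{(2k+1)!!},\qquad V_{ij}=\sum_{k,l\ge1}V_{ij}^{kl}z^kw^l,\qquad
\Delta=\sum V_{ij}^{kl}\frac{\p^2}{\p\xi_{i,k}\p\xi_{j,l}},
\end{equation}
and set $t_{i,0}=0$. Let $\mathcal F(T)=\sum_g\ve^{2g-2}\la\exp\sum_kT_k\tau_k\ra_g$ be the generating series of $\psi$-class intersection numbers, summed in $T_1$ by the dilaton equation. Define
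\[
\tau_i(\xi_i)=(-t_{i,1})^{1/24}\exp\mathcal F(T),\qquad T_k=\delta_{k1}+t_{i,k}+\ve\,(2k+1)!!\,\xi_{i,2k+1}.
\]
We use the following form of the graph expansion of the recursion.

\begin{prop}[\cite{Eyn,DOSS}]\label{graph}
The series $Z(\xi)=\rme^{\Delta/2}\prod_i\tau_i(\xi_i)=1+O(\ve)$ satisfies
\[
\log Z(\xi)=\sum_{g\ge2}\ve^{2g-2}F_g+W(\xi).
\]
Each coefficient in $\ve$ is a polynomial in finitely many $\xi_{i,k}$. Moreover
\begin{equation}\label{repro}
\omega_{g,n}(z_1,\dots,z_n)=\la\phi_{z_1},\dots,\phi_{z_n}\ra_g,\qquad\text{where}\quad\phi_z(t)=\int_0^tB(\cdot,z).
\end{equation}
\end{prop}

Now let $M$ be an analytic generalized Frobenius manifold \cite{LQZ}, with metric $\la\ ,\,\ra$, unity $e$, Euler vector field $E$ and skew-symmetric grading operator $\mu$. We allow $e$ to be flat. Fix a point $v$ at which the operator $\mathcal U$ of multiplication by $E$ has distinct eigenvalues $u_1,\dots,u_N$, and let $f_1,\dots,f_N$ be an orthonormal eigenbasis. The recursion
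\begin{equation}\label{Rrec}
[R_{k+1},\mathcal U]=(k+\mu)R_k,\qquad R_0=1,
\end{equation}
determines a series $R(x)=\sum R_kx^k$. Given $\bq(x)=\sum_{l\ge1}\bq_lx^l$ with $\bq_l\in T_vM$, define the coefficients in \eqref{coeffs} by
\begin{equation}\label{givental}
\begin{aligned}
\sum_kt_{i,k}x^k&=\la R(-x)f_i,\bq(x)\ra,\\
\sum_{k,l}(2k+1)!!\,(2l+1)!!\,V_{ij}^{2k+1,2l+1}x^ky^l&=\frac{\delta_{ij}-\la R(-x)f_i,R(-y)f_j\ra}{x+y},
\end{aligned}
\end{equation}
the other $V_{ij}^{kl}$ being zero. If all $t_{i,1}\ne0$, Proposition \ref{graph} becomes Givental's formula, and we take it as the definition of the free energies of $M$ at $(v,\bq)$.

The primary free energies correspond to $\bq=-x\sum_{p\ge0}x^p\nabla_e^pe$, see \cite{Tel,GZ}. When $e$ is flat, the descendant free energies with finitely many nonzero times correspond to polynomials $\bq$ \cite{Giv}, and they solve the loop equation \cite{DZ}. For the Virasoro constraints satisfied by Givental's formula when $e$ is not flat, see \cite{GZ}.

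\begin{lem}\label{conv}
Suppose $\|\bq_l\|\le C^ll!$ and $t_{i,1}\neq0$ for all $i$. Then \eqref{givental} defines a local spectral curve. The bound on $\bq$ holds in both cases just described.
\end{lem}

\begin{proof}
Since $\mu$ has zero diagonal in the basis $f_i$, the recursion \eqref{Rrec} gives $\|R_{k+1}\|\le C(k+1)\|R_k\|$. Hence $|t_{i,k}|\le C^kk!$ after enlarging $C$. The coefficient of $x^ky^l$ in the second line of \eqref{givental} is an alternating sum of $l+1$ coefficients of the numerator, so it is at most $(l+1)C^{k+l+1}(k+l+1)!\le C_1^{k+l+1}k!\,l!$. As $(2k+1)!!\ge2^kk!$, the series \eqref{coeffs} converge. Finally, in flat coordinates $\nabla_e^pe$ is the $(p+1)$-st derivative of an integral curve of $e$, and Cauchy's estimate applies to it.
\end{proof}

\begin{rmk}
Put $\lambda=u_i+z^2/2$ and $I_i=\sum_k(-1)^kR_kf_i\,z^{2k-1}/(2k-1)!!$. By \eqref{Rrec}, $I_i$ solves the Gauss--Manin equation $(\mathcal U-\lambda)\p_\lambda I_i=(\mu+\frac12)I_i$, and
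\[
S_i=-2\sum_{l\ge1}\la\bq_l,\p_\lambda^{-l-1}I_i\ra ,
\]
with primitives taken from $u_i$. Thus the actions are built from the periods that enter the loop equation.
\end{rmk}

\section{The instanton formula}

For $r>0$ denote by $D_i(r)$ the connected component of the set $|S_i|<r$ which contains the origin.

\begin{defn}\label{adm}
The level $r$ is \emph{admissible} if there are simply connected domains $U_i=-U_i\subset\mathbb C$ containing $0$ with the following properties.
\begin{enumerate}
\item $S_i$ extends holomorphically to $U_i$. The set $D_i(r)$ has compact closure in $U_i$ and contains no critical point of $S_i$ other than $0$.
\item $V_{ii}$ extends holomorphically to $U_i\times U_i$. For $i\ne j$, $V_{ij}$ extends holomorphically to a neighborhood of
\[
\bigl\{(z,w)\in\overline{D_i(r)}\times\overline{D_j(r)}\ \big|\ |S_i(z)|+|S_j(w)|\le r\bigr\}.
\]
\end{enumerate}
A \emph{test function} of level $r$ is a tuple $\varphi$ of holomorphic functions on the sets $D_i(r)$ with $|\varphi_i|\le C(r-|S_i|)^{-C}$ for some $C$.
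\end{defn}

All small levels are admissible. Note that critical points are allowed on the boundary of $D_i(r)$.

For $z\ne0$ in the $i$-th chart let $\Theta_{i,z}(t)=\int_{-z}^z\int_0^tB$. This is the tuple of germs whose $j$-th entry is
\[
\delta_{ij}\log\frac{z-t}{z+t}+V_{ij}(z,t)-V_{ij}(-z,t).
\]
Put $\chi_i(z)=\frac12V_{ii}(z,z)-V_{ii}(z,-z)+\frac12V_{ii}(-z,-z)$ and
\begin{equation}\label{Psi}
\Psi_i(z;\xi)=\frac{dz}{2z}\exp\Bigl(\chi_i(z)+\xi_i(z)-\xi_i(-z)+W(\xi+\Theta_{i,z})-W(\xi)\Bigr).
\end{equation}
At $\xi=0$, the product $\rme^{-S_i/\ve}\Psi_i$ is the usual regularization of
\[
\exp\sum_{g,n}\frac{\ve^{2g-2+n}}{n!}\int_{-z}^z\!\cdots\!\int_{-z}^z\omega_{g,n},
\]
which in a matrix model is the weight of one eigenvalue placed at $z$.

Given test functions $\varphi_1,\dots,\varphi_n$, let $\Psi_{i,j}(z)=\Psi_{i,j}(z;\varphi_1,\dots,\varphi_n)$ be the coefficient of $\ve^js_1\cdots s_n$ in $\Psi_i(z;\sum s_a\varphi_a)$. It is a meromorphic differential on $D_i(r)$ with its only pole at $0$, and it involves finitely many $\omega_{h,k}$. For example,
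\[
\Psi_{i,0}(z)=\frac{\rme^{\chi_i(z)}dz}{2z}\prod_{a=1}^n\bigl(\varphi_{a,i}(z)-\varphi_{a,i}(-z)\bigr).
\]

\begin{thm}\label{main}
Let $r$ be an admissible level of a local spectral curve, and let $\varphi_1,\dots,\varphi_n$, $n\ge0$, be test functions of level $r$. There is a constant $c$ such that for every $L\ge0$, as $m=2g-2+n\to\infty$,
\begin{equation}\label{master}
\la\varphi_1,\dots,\varphi_n\ra_g=\frac1{2\pi}\sum_{i=1}^N\sum_{j=0}^{L-1}\Gamma(m-j)\Res_{z=0}\frac{\Psi_{i,j}(z)}{S_i(z)^{m-j}}
+O\bigl(m^c\,\Gamma(m-L)\,r^{-m}\bigr).
\end{equation}
\end{thm}

The case $L=0$ bounds the growth of all correlators in terms of any admissible level. Since $c$ does not depend on $L$, formula \eqref{master} is a complete asymptotic expansion as soon as the residues have size $r^{-m}$ up to a power of $m$.

We begin the proof by changing coordinates. Put $\rho=(3r/2)^{1/3}$.

\begin{lem}\label{airycoord}
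The odd function $y=(3S_i/2)^{1/3}$ maps $D_i(r)$ biholomorphically onto the disc $|y|<\rho$. Passing to the coordinates $y$ does not change the $\omega_{g,n}$ or the $\Psi_i$, and the new kernels $V_{ij}(y,y')$ have the following properties for some $\eta>0$.
\begin{enumerate}
\item For $i\ne j$, $V_{ij}$ is holomorphic and bounded for $|y|,|y'|<\rho$, $|y|^3+|y'|^3<\rho^3+\eta$.
\item $V_{ii}$ is holomorphic for $|y|,|y'|<\rho$, and
\[
|\operatorname{Re}V_{ii}(y,y')|\le C\log\frac{2\rho}{\rho-\min(|y|,|y'|)} .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The map $S_i$ from $D_i(r)$ to the disc of radius $r$ is proper, and it is a connected covering over the punctured disc. Hence $0$ is its only zero and its degree is three, which gives the first claim.

The recursion \eqref{TR} depends only on $S$, $B$ and the involutions, and the same is true of $\Theta_{i,z}$. For $i\neq j$ the kernel $V_{ij}$ is simply pulled back, so (1) follows from compactness. The kernel $V_{ii}$ acquires the summand
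\[
\ell(y,y')-\ell(y,0)-\ell(0,y')+\ell(0,0),\qquad\ell(y,y')=\log\frac{z(y)-z(y')}{y-y'} .
\]
This adds $\log\bigl(y\,z'(y)/z(y)\bigr)$ to $\chi_i$, so $\rme^{\chi_i}dz/2z$ is unchanged. The function $z(y)$ is bounded and univalent. Cauchy's estimate from above and Koebe's distortion theorem from below give the bound in (2) for $\operatorname{Re}\ell$.
\end{proof}

In the next two sections we work in these coordinates. Thus every action equals $S(y)=\frac23y^3$, and every $\tau_i$ is the same function $\tau$.

\section{The Witten--Kontsevich tau function at large order}

By the Witten--Kontsevich theorem \cite{Kon}, $\tau=1+\ve(\xi_1^3/6+\xi_3/8)+\cdots$ is a tau function of the KP hierarchy with times $\xi_1,\xi_2,\dots$. We recall some standard facts on KP tau functions \cite{DJKM,HB}. Define polynomials $h_{pq}(\xi)$ by
\begin{equation}\label{hooks}
\frac{\rme^{\xi(z)-\xi(w)}-1}{z-w}=\sum_{p,q\ge0}h_{pq}(\xi)z^pw^q .
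\end{equation}
Up to the sign $(-1)^q$, these are the Schur functions of hooks. Let $[z]$ denote the germ $t\mapsto-\log(1-t/z)$. A tau function with $\tau(0)=1$ has affine coordinates $A_{pq}$ defined by
\[
K(z,w):=\frac{\tau([z]-[w])}{w-z}=\frac1{w-z}+\sum_{p,q\ge0}A_{pq}z^{-p-1}w^{-q-1},
\]
and it is recovered from them by the Giambelli expansion
\begin{equation}\label{giambelli}
\tau=\sum_{k\ge0}\frac1{k!}\sum_{p_1,q_1,\dots,p_k,q_k}\ \prod_{a=1}^kA_{p_aq_a}\cdot\det\bigl(h_{p_aq_b}\bigr)_{a,b=1}^k .
\end{equation}

For the Witten--Kontsevich tau function one has \cite{Zhou,BY}
\begin{equation}\label{airyK}
K(z,w)=\frac{w\,\sfa(z)\sfb(-w)+z\,\sfb(z)\sfa(-w)}{w^2-z^2},
\end{equation}
where $\sfa(z)=\sum_k\sfa_k\,\ve^kS(z)^{-k}$ and $\sfb(z)=\sum_k\sfb_k\,\ve^kS(z)^{-k}$ are the Airy series, with
\[
\sfa_k=\frac{(\frac16)_k(\frac56)_k}{k!},\qquad\sfb_k=\frac{(-\frac16)_k(\frac76)_k}{k!}.
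\]
Hence $A_{pq}=\ve^ma_{pq}$ with a constant $a_{pq}$ if $p+q+1=3m$, and $A_{pq}=0$ if $3\nmid p+q+1$. For instance $a_{20}=a_{02}=\frac5{24}$ and $a_{11}=-\frac7{24}$.

Define $\delta A_{pq}(y)$ by the expansion at $z=w=\infty$
\begin{equation}\label{deltaA}
-K(z,y)K(-y,w)=\sum_{p,q\ge0}\delta A_{pq}(y)\,z^{-p-1}w^{-q-1}.
\end{equation}
The coefficient $[\ve^j]\delta A_{pq}(y)$ is a constant multiple of $y^{p+q-3j}$.

\begin{lem}\label{vertex}
Regard the $A_{pq}$ in \eqref{giambelli} as independent variables. Then
\[
\sum_{p,q}\delta A_{pq}(y)\frac{\p\tau}{\p A_{pq}}=X(y)\tau-K(-y,y)\,\tau,\qquad
X(y)\tau:=\frac{\rme^{\xi(y)-\xi(-y)}}{2y}\,\tau\bigl(\xi+[-y]-[y]\bigr).
\]
\end{lem}

\begin{proof}
The operator $X(y)$ is a vertex operator of the KP hierarchy, so $\tau+sX(y)\tau$ is a tau function \cite{DJKM}. We work modulo $s^2$. Its value at $\xi=0$ is $1+sK(-y,y)$. By Fay's identity, the value of $X(y)\tau$ at $\xi=[z]-[w]$ equals
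\[
(w-z)\bigl(K(z,w)K(-y,y)-K(z,y)K(-y,w)\bigr).
\]
Therefore the normalized tau function $\tau+s\bigl(X(y)\tau-K(-y,y)\tau\bigr)$ has affine coordinates $A_{pq}+s\,\delta A_{pq}(y)$. It remains to apply \eqref{giambelli}.
\end{proof}

The same variation governs the large order behavior of the affine coordinates.

\begin{lem}\label{airy}
For every $L\ge0$, uniformly in $p+q+1=3m$,
\[
a_{pq}=\frac1{2\pi}\sum_{j=0}^{L-1}\Gamma(m-j)\Res_{y=0}\frac{[\ve^j]\delta A_{pq}(y)\,dy}{S(y)^{m-j}}+O\bigl(m\,\Gamma(m-L)\,(3/2)^m\bigr).
\]
In particular $|a_{pq}|\le Cm\,\Gamma(m)(3/2)^m$.
\end{lem}

\begin{proof}
We have $\Gamma(\frac16)\Gamma(\frac56)=2\pi$ and $\Gamma(-\frac16)\Gamma(\frac76)=-2\pi$. The inverse factorial expansion of a ratio of Gamma functions \cite[(5.11.19)]{DLMF} then gives
\begin{equation}\label{invfact}
\begin{aligned}
\sfa_k&=\frac1{2\pi}\sum_{j<L}(-1)^j\sfa_j\Gamma(k-j)+O(\Gamma(k-L)),\\
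\sfb_k&=-\frac1{2\pi}\sum_{j<L}(-1)^j\sfb_j\Gamma(k-j)+O(\Gamma(k-L)).
\end{aligned}
\end{equation}
Consider the coefficient of $\ve^m$ in the numerator of \eqref{airyK} on the torus $|z|=|w|=1$, where $|S|=2/3$. The products in which both factors have order at least $L$ in $\ve$ sum to $O(\Gamma(m-L)(3/2)^m)$. In each remaining product we apply \eqref{invfact} to the factor of large order. Up to an error of the same size, the result is $w^2-z^2$ times
\begin{equation}\label{Ksharp}
\frac1{2\pi}\sum_{j<L}\Gamma(m-j)\,[\ve^j]\Bigl(\frac{K(-z,w)}{S(z)^{m-j}}+\frac{K(z,-w)}{S(-w)^{m-j}}\Bigr).
\end{equation}

The two poles at $w=-z$ in \eqref{Ksharp} cancel. So the error is a homogeneous Laurent polynomial with $O(m)$ terms which is divisible by $w^2-z^2$. The coefficients of the quotient are partial sums of its coefficients, so they are $O(m\,\Gamma(m-L)(3/2)^m)$.

Finally, let $l\ge1$. At each order in $\ve$, the differential $-S(y)^{-l}K(z,y)K(-y,w)\,dy$ is rational in $y$, with poles only at $0$, $z$ and $-w$. Its residue at $0$ is therefore $S(z)^{-l}K(-z,w)+S(-w)^{-l}K(z,-w)$. With $l=m-j$ this identifies \eqref{Ksharp} with the sum in the lemma.
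\end{proof}

\section{The hook expansion and the proof of Theorem \ref{main}}

Let $\Lambda=\mathbb C[s_1,\dots,s_n]/(s_1^2,\dots,s_n^2)$, normed by the sum of the absolute values of the coefficients. We evaluate $Z$ at $\xi=\sum s_a\varphi_a$ and write $Z=\sum Z_m\ve^m$ with $Z_m\in\Lambda$. The letters $C$ and $c$ denote constants which may change from line to line. They do not depend on $L$, although the constants implied by $O$ may.

A \emph{hook} is a triple $\alpha=(i,p,q)$ with $1\le i\le N$ and $3\mid p+q+1$. Its \emph{order} is $m(\alpha)=(p+q+1)/3$, and we put $a_\alpha=a_{pq}$. Applying $\rme^{\Delta/2}$ to the product of the expansions \eqref{giambelli}, we obtain the finite sum
\begin{equation}\label{hookexp}
Z_m=\sum_k\frac1{k!}\sum_{m_1+\dots+m_k=m}a_{\alpha_1}\cdots a_{\alpha_k}\,H(\alpha_1,\dots,\alpha_k).
\end{equation}
Here the inner sum runs over hooks $\alpha_a=(i_a,p_a,q_a)$ of orders $m_a$, and
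\[
H(\alpha_1,\dots,\alpha_k)=\rme^{\Delta/2}\det\bigl(\delta_{i_ai_b}h_{p_aq_b}(\xi_{i_a})\bigr).
\]

\begin{lem}\label{Hbound}
Let $\alpha_1,\dots,\alpha_k$ have total order $m$, and suppose $H=H(\alpha_1,\dots,\alpha_k)\ne0$.
\begin{enumerate}
\item Any $l$ of the hooks have total order at least $l^2/(6N)$.
\item If $d=m-m_1$, then $\|H\|\le m^cC^{d+1}\rho^{-3m}$.
\item For each $\delta>0$ there are $\kappa>1$ and $C_\delta$ with the following property. If $m$ is large and all $m_a\le(1-\delta)m$, then
\[
\|H\|\le(C_\delta m)^k\,\rme^{C_\delta k^2}\prod_a\bigl(\kappa\rho^3m_a/m\bigr)^{-m_a}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The determinant vanishes unless the pairs $(i_a,p_a)$ are distinct. For $l$ distinct pairs we have $\sum(p_a+1)\ge l^2/(2N)$, which gives (1).

By \eqref{hooks}, $H$ is the Taylor coefficient of $\prod z_a^{p_a}w_a^{q_a}$ in
\[
\Phi=\rme^{\Delta/2}\det\Bigl(\delta_{i_ai_b}\frac{\rme^{\xi_{i_a}(z_a)-\xi_{i_a}(w_b)}-1}{z_a-w_b}\Bigr).
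\]
For points $y_b$ in charts $j_b$ and signs $\sigma_b=\pm1$ we have
\begin{equation}\label{gauss}
\rme^{\Delta/2}\exp\sum_b\sigma_b\xi_{j_b}(y_b)=\exp\Bigl(\sum_b\sigma_b\xi_{j_b}(y_b)+\frac12\sum_{b,b'}\sigma_b\sigma_{b'}V_{j_bj_{b'}}(y_b,y_{b'})\Bigr).
\end{equation}
Thus $\Phi$ is a sum of at most $2^kk!$ terms. Each is, up to sign, an expression \eqref{gauss} in at most $2k$ points, divided by a product $\prod_a(z_a-w_{\pi(a)})$ for a permutation $\pi$. For fixed $\pi$ the sum of the numerators vanishes on each hyperplane $z_a=w_{\pi(a)}$. Hence $\Phi$ is holomorphic on every polydisc on which the kernels are, and we can apply Cauchy's estimate on a torus. Because $s_a^2=0$, the factor $\exp\sum\sigma_b\xi(y_b)$ has norm at most $\bigl(1+2k\max|\varphi_a(y_b)|\bigr)^n$.

For (2), fix $\rho_0\le\rho/4$ with $\rho_0^3<\eta$ and take
\[
|z_1|=\rho\Bigl(1-\frac1{4m}\Bigr),\quad|w_1|=\rho\Bigl(1-\frac1{2m}\Bigr),\quad|z_a|=\rho_0,\quad|w_a|=\frac{\rho_0}2\quad(a\ge2).
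\]
The only denominator that can be small is $z_1-w_1$, which costs a factor $Cm$. By Lemma \ref{airycoord}, the four terms of the quadratic form in \eqref{gauss} which involve only $z_1,w_1$ cost $m^c$, and all the others together cost $\rme^{Ck^2}$. The test functions cost $(Ckm^c)^n$. So $\|\Phi\|\le m^c\rme^{Ck^2}$ on this torus. By (1) we have $(k-1)^2\le6Nd$, so $\rme^{Ck^2}\le C^{d+1}$. Cauchy's estimate now gives (2).

For (3), choose $\kappa>1$ and $\rho_1>0$ such that
\[
\rho_1^3+\kappa(1-\delta)\rho^3<\rho^3,\qquad2\rho_1^3+\kappa\rho^3<\rho^3+\eta,
\]
and put $\varrho_a=(\rho_1^3+\kappa\rho^3m_a/m)^{1/3}$. Let $|z_a|$ be $\varrho_a$ rounded down to a multiple of $1/m$, and let $|w_a|=|z_a|-1/(2m)$. All denominators then have modulus at least $1/(2m)$. All points stay in a fixed compact subset of the disc, and $\varrho_a^3+\varrho_b^3<\rho^3+\eta$ for $a\ne b$. By Lemma \ref{airycoord}, $\|\Phi\|\le(C_\delta m)^k\rme^{C_\delta k^2}$. The rounding changes Cauchy's estimate by at most $(1+C_\delta/m)^{3m}$, which is bounded. This gives (3).
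\end{proof}

From now on we write
\[
\gamma_m=m^c\,\Gamma(m)\,r^{-m},
\]
with $c$ sufficiently large and independent of $L$. Recall that $r=\frac23\rho^3$.

\begin{prop}\label{onehook}
For every $L\ge0$, the terms of \eqref{hookexp} in which all hooks have order at most $m-L$ sum to $O(\gamma_{m-L})$.
\end{prop}

\begin{proof}
We bound the sum of the norms, distinguishing three ranges.

\emph{One hook is large.} Suppose that a largest hook has order $m-d$. There are at most $3Nm$ choices for it, and at most $C^d$ choices for the list of the other hooks. For $d\ge1$, Lemma \ref{airy} shows that the product of the other coefficients $a_\alpha$ is at most $C^d\Gamma(d)$. By Lemma \ref{Hbound}(2), these terms contribute at most
\[
m^c\,C^{d+1}\,\Gamma(d)\,\Gamma(m-d)\,r^{-m},
\]
where $\Gamma(d)$ is to be omitted for $d=0$. Fix $\delta\in(0,\frac12)$ so small that, for large $m$, this bound at least halves when $d\le\delta m$ increases by one. The terms with $L\le d\le\delta m$ then sum to $O(\gamma_{m-L})$.

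\emph{No hook is large, and there are few hooks.} Suppose all $m_a\le(1-\delta)m$ and $k\le\delta'\sqrt m$. Since $\Gamma(x)\le\rme\,(x/\rme)^x$ for $x\ge1$, Lemma \ref{airy} gives
\begin{equation}\label{proda}
\prod_a|a_{\alpha_a}|\le(Cm)^k(3/2)^m\prod_a(m_a/\rme)^{m_a}.
\end{equation}
By Lemma \ref{Hbound}(3), each term is at most $m^{Ck}\rme^{C_\delta k^2}\bigl(m/(\rme\kappa r)\bigr)^m$ for large $m$. There are at most $(3Nm^2)^k$ terms with $k$ hooks. The total is therefore at most
\[
\Gamma(m)\,r^{-m}\,\kappa^{-m}\exp\bigl(C_\delta\delta'^2m+O(\sqrt m\log m)\bigr).
\]
We fix $\delta'>0$ with $C_\delta\delta'^2<\log\kappa$. Then this is exponentially smaller than $\Gamma(m)r^{-m}$.

\emph{There are many hooks.} Suppose $k>\delta'\sqrt m$. At least $k/2$ hooks have order at most $2m/k\le2\sqrt m/\delta'$. By Lemma \ref{Hbound}(1), their total order is at least $\beta m$, where $\beta=\delta'^2/(24N)$. Hence, for large $m$,
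\[
\prod_a(m_a/m)^{m_a}\le\bigl(2/(\delta'\sqrt m)\bigr)^{\beta m}.
\]
We have $k^2\le6Nm$, so $(Cm)^k\le C^m$ in \eqref{proda}. Also $\|H\|\le C^m$ by Lemma \ref{Hbound}(2), and there are at most $C^m$ terms. The total is at most $C_1^m\,m^{-\beta m/2}\,\Gamma(m)$ for a constant $C_1$, which is $O(\gamma_{m-L})$ for every $L$.
\end{proof}

We now sum the remaining terms. Let $\kappa_0(y)=K(-y,y)\,dy$, which does not depend on $\xi$.

\begin{prop}\label{Zasym}
For every $L\ge0$,
\[
Z_m=\frac1{2\pi}\sum_{i=1}^N\sum_{j<L}\Gamma(m-j)\Res_{y=0}\frac{[\ve^j]\bigl((\Psi_i(y;\xi)-\kappa_0(y))\,Z\bigr)}{S(y)^{m-j}}+O(\gamma_{m-L}).
\]
\end{prop}

\begin{proof}
For any triple $\alpha=(i,p,q)$ let $G_\alpha=\sum_dG_{\alpha,d}\,\ve^d$ be the result of applying $\rme^{\Delta/2}$ to $\prod_j\tau(\xi_j)$ after the $i$-th factor has been differentiated in $A_{pq}$. If $m>2L$, a term of \eqref{hookexp} has at most one hook of order greater than $m-L$. So Proposition \ref{onehook} gives
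\begin{equation}\label{linear}
Z_m=\sum_{d<L}\ \sum_{m(\alpha)=m-d}a_\alpha G_{\alpha,d}+O(\gamma_{m-L}).
\end{equation}
By Lemma \ref{Hbound}(2), $G_{\alpha,d}=O(m^c\rho^{-3m})$ for the $O(m)$ hooks in this sum.

Insert the expansion of $a_\alpha$ from Lemma \ref{airy}, with $L-d$ terms. The errors sum to $O(\gamma_{m-L})$. By the homogeneity of $[\ve^j]\delta A_{pq}(y)$, the residue in that lemma vanishes for pairs $(p,q)$ of any other size, so we may extend the sum to all $(p,q)$. Collecting the terms with the same Gamma factor, we find that the main term of \eqref{linear} is
\[
\frac1{2\pi}\sum_i\sum_{j<L}\Gamma(m-j)\Res_{y=0}\frac{dy}{S(y)^{m-j}}\,[\ve^j]\sum_{p,q}\delta A_{pq}(y)\,G_{(i,p,q)}.
\]

By Lemma \ref{vertex}, the innermost sum equals $\rme^{\Delta/2}\bigl(X_i(y)-K(-y,y)\bigr)\prod_j\tau(\xi_j)$, where $X_i$ acts on the $i$-th factor. Move $\rme^{\Delta/2}$ past the factor $\rme^{\xi_i(y)-\xi_i(-y)}$. This produces the scalar $\rme^{\chi_i(y)}$ and shifts each $\xi_j(t)$ by $V_{ij}(y,t)-V_{ij}(-y,t)$. Together with the shift of $\xi_i$ by $[-y]-[y]=\log\frac{y-t}{y+t}$, this is the shift by $\Theta_{i,y}$. Hence
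\[
\rme^{\Delta/2}X_i(y)\prod_j\tau(\xi_j)\,dy=\frac{dy}{2y}\,\rme^{\chi_i(y)+\xi_i(y)-\xi_i(-y)}Z(\xi+\Theta_{i,y})=\Psi_i(y;\xi)\,Z(\xi).
\]
At each order in $\ve$ these are identities between Laurent series in $y$ whose coefficients are polynomials in $\xi$. The proposition follows.
\end{proof}

To take the logarithm we use a variant of a lemma of Bender \cite{Ben}.

\begin{lem}\label{bender}
If $Z=1+\sum_{m\ge1}Z_m\ve^m$ with $Z_m=O(\gamma_m)$, then for every $L\ge1$
\[
[\ve^m]\log Z=\sum_{d<L}Z_{m-d}\,[\ve^d]Z^{-1}+O(\gamma_{m-L}).
\]
\end{lem}

\begin{proof}
We use the elementary estimate $\sum_{a=L}^{m-L}\gamma_a\gamma_{m-a}=O(\gamma_{m-L})$. Let $P$ be the part of $Z$ of degree less than $L$, and write $Z=P(1+f)$. The coefficients of $1/P$ and of $\log P$ grow at most geometrically. Therefore $f_m=0$ for $m<L$, $f_m=O(\gamma_m)$, and
\[
f_m=\sum_{d<L}Z_{m-d}\,[\ve^d]Z^{-1}+O(\gamma_{m-L}).
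\]
The coefficients $l_m$ of $\log(1+f)$ satisfy
\[
l_m=f_m-\sum_{a=L}^{m-L}\frac am\,l_af_{m-a}.
\]
Since $\gamma_{m-L}=o(\gamma_m)$, induction gives $l_m=O(\gamma_m)$. The same relation then gives $l_m=f_m+O(\gamma_{m-L})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to treat $L\ge1$: the case $L=0$ follows from $L=1$ and Cauchy's estimate of the residue on the circle $|y|=\rho(1-1/m)$.

Proposition \ref{onehook} with $L=0$ shows that Lemma \ref{bender} applies. Substitute into that lemma the expansion of $Z_{m-d}$ from Proposition \ref{Zasym}, with $L-d$ terms. The factors $Z$ and $Z^{-1}$ cancel, and we get
\[
[\ve^m]\log Z=\frac1{2\pi}\sum_i\sum_{j<L}\Gamma(m-j)\Res_{y=0}\frac{[\ve^j]\bigl(\Psi_i(y;\xi)-\kappa_0(y)\bigr)}{S(y)^{m-j}}+O(\gamma_{m-L}).
\]
For $n\ge1$ take the coefficient of $s_1\cdots s_n$. The term $\kappa_0$ drops out, and Proposition \ref{graph} gives \eqref{master}.

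For $n=0$ let $m=2g-2$, so that $F_g=\la S\ra_g/(2m)$. Denote by $\Psi_{i,j}$ the coefficients for $n=0$, and put
\[
Q_j=\sum_i\Res_{z=0}S_i^{\,j-m}\,\Psi_{i,j}.
\]
Integrating over the boundaries of the $D_i(r)$ shows that $Q_j=O(r^{-m})$. By \eqref{dilaton} and the vanishing of $\la S,\cdot,\cdot\ra_0$, the derivative of $\Psi_i(z;\xi)$ at $\xi=0$ in the direction $S$ is $(2S_i+2\ve^2\p_\ve)\Psi_i(z;0)$. So the case $n=1$ gives
\[
\la S\ra_g=\frac1\pi\sum_{j<L}\bigl(\Gamma(m+1-j)+j\,\Gamma(m-j)\bigr)Q_j+O(\gamma_{m+1-L}).
\]
The factor in brackets is $m\,\Gamma(m-j)$. Dividing by $2m$ yields \eqref{master}.
\end{proof}

\section{Poles and saddle points}

We return to the original coordinates $z$ and evaluate the residues in \eqref{master}. The series $W$ is invariant under $(\xi,\ve)\mapsto(-\xi,-\ve)$, and $\Theta_{i,-z}=-\Theta_{i,z}$. Hence $z\mapsto-z$ multiplies $\Psi_{i,j}$ by $(-1)^{j+n}$. Since $m\equiv n$ modulo $2$, the differential $S_i^{\,j-m}\Psi_{i,j}$ is invariant, and the points $z$ and $-z$ contribute equally.

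Fix $r_1$ so small that it is admissible and all $V_{ij}$ are holomorphic on $D_i(r_1)\times D_j(r_1)$.

\begin{thm}\label{pole}
Let $z_1,\dots,z_n$ be nonzero points of the sets $D_j(r_1)$. Suppose that $z_1$ lies in the $i$-th chart and that $|S(z_1)|<|S(z_a)|$ for $a\ge2$. Then for every $L$, as $m=2g-2+n\to\infty$,
\[
\omega_{g,n}(z_1,\dots,z_n)=\frac1\pi\sum_{j<L}\frac{\Gamma(m-j)}{S_i(z_1)^{m-j}}\,\Psi_{i,j}(z_1;\phi_{z_2},\dots,\phi_{z_n})+O\Bigl(\frac{\Gamma(m-L)}{|S_i(z_1)|^m}\Bigr).
\]
The leading term is
\[
\frac{\Gamma(m)}{S_i(z_1)^m}\,\frac{\rme^{\chi_i(z_1)}dz_1}{2\pi z_1}\prod_{a=2}^n\int_{-z_1}^{z_1}B(\cdot,z_a).
\]
\end{thm}

\begin{proof}
The level $r=|S_i(z_1)|$ is admissible, and the $\phi_{z_a}$ are test functions of this level. By \eqref{repro} we may apply Theorem \ref{main}. In each residue, move the contour to a level slightly above $r$. The only poles crossed are at $\pm z_1$ in the $i$-th chart. They come from the term $\phi_{z_1}(z)-\phi_{z_1}(-z)$ in \eqref{Psi}, and $\phi_{z_1}(z)$ has residue $-dz_1$ at $z=z_1$. Hence each of them contributes $S_i(z_1)^{j-m}\Psi_{i,j}(z_1;\phi_{z_2},\dots,\phi_{z_n})$. The integrals over the new contours are exponentially smaller than $r^{-m}$. The factor $m^c$ in the error is removed by first taking $L$ larger.
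\end{proof}

\begin{cor}
Let $M$ be a semisimple generalized Frobenius manifold and let $(v,\bq)$ be as in Lemma \ref{conv}. Then for all small $z\neq0$ in the chart at $u_i$,
\[
\omega_{g,1}(z)=\frac{\Gamma(2g-1)}{S_i(z)^{2g-1}}\,\frac{\rme^{\chi_i(z)}dz}{2\pi z}\,\bigl(1+O(1/g)\bigr).
\]
In particular, the genus expansion of the one-point loop amplitude of $M$ always diverges.
\end{cor}

We turn to the free energies. Let $z_*$ be a simple critical point of $S_i$ on the boundary of $D_i(r)$, and put $A=S_i(z_*)$. Near $z_*$ the set $|S_i|<r$ consists of two opposite sectors. Exactly one of them lies in $D_i(r)$. Indeed, otherwise a loop through $z_*$ in $D_i(r)\cup\{z_*\}$ would enclose points with $|S_i|>r$, contradicting the maximum principle in the simply connected domain $U_i$.

Let $\nu$ be the square root of $-A/S_i''(z_*)$ for which $z_*-t\nu\in D_i(r)$ for small $t>0$. Let $\mathcal C$ be a short arc through $z_*$ on which $S_i/A$ is real and at least $1$, oriented by the tangent vector $\rmi\nu$. Define constants $C_l(z_*)$ by the termwise Laplace expansion, as $\epsilon\to+0$,
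\begin{equation}\label{Cl}
\frac1{2\pi^2\rmi}\sum_{j\ge0}(A\epsilon)^j\int_{\mathcal C}\exp\Bigl(\frac{A-S_i(z)}{A\epsilon}\Bigr)\Psi_{i,j}(z)\sim\sum_{l\ge0}C_l(z_*)\,\epsilon^{l+1/2}.
\end{equation}
The left-hand side is the one-instanton amplitude. Its first coefficient is
\begin{equation}\label{C0}
C_0(z_*)=\frac{\nu\,\rme^{\chi_i(z_*)}}{(2\pi)^{3/2}z_*}\prod_{a=1}^n\bigl(\varphi_{a,i}(z_*)-\varphi_{a,i}(-z_*)\bigr).
\end{equation}

\begin{thm}\label{saddle}
Let $r$ be admissible, and suppose that the critical points of the $S_i$ on the boundaries of the $D_i(r)$ are simple. Let $\varphi_1,\dots,\varphi_n$, $n\ge0$, be holomorphic near the closures of the $D_i(r)$. Then for every $L$, as $m=2g-2+n\to\infty$,
\[
\la\varphi_1,\dots,\varphi_n\ra_g=\sum_{\pm z_*}S(z_*)^{-m}\sum_{l<L}C_l(z_*)\,\Gamma\bigl(m-l-\tfrac12\bigr)+O\Bigl(\Gamma\bigl(m-L-\tfrac12\bigr)r^{-m}\Bigr).
\]
The outer sum has one term for each pair $\pm z_*$ of these critical points. For $n=0$ and a single pair this is \eqref{intro}, and $C_0\ne0$.
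\end{thm}

\begin{proof}
By Definition \ref{adm}, the $\Psi_{i,j}$ are holomorphic near the closure of $D_i(r)$, except at $0$. Compute the residues in \eqref{master} on a contour which follows the arcs $\mathcal C$ near the critical points and runs just outside $D_i(r)$ elsewhere. Off the arcs we have $|S_i|>r$, so that part is exponentially smaller than $r^{-m}$.

On $\mathcal C$ put $t=S_i/A-1\ge0$. The two halves of the arc together turn $A^j\Psi_{i,j}$ into a convergent series $\sum_{k\ge0}b_{jk}\,t^{k-1/2}dt$. We have
\[
\Gamma(m-j)\int_0^\infty\frac{t^{k-1/2}\,dt}{(1+t)^{m-j}}=\Gamma\bigl(k+\tfrac12\bigr)\,\Gamma\bigl(m-j-k-\tfrac12\bigr).
\]
By Watson's lemma, the pair $\pm z_*$ therefore contributes to \eqref{master} the asymptotic series
\[
\frac{A^{-m}}{2\pi^2\rmi}\sum_{j,k}b_{jk}\,\Gamma\bigl(k+\tfrac12\bigr)\,\Gamma\bigl(m-j-k-\tfrac12\bigr).
\]
The same substitution in \eqref{Cl} gives $2\pi^2\rmi\,C_l=\sum_{j+k=l}b_{jk}\Gamma(k+\frac12)$. Taking enough terms in \eqref{master} completes the proof.
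\end{proof}

\begin{rmk}
Suppose $N=1$, $V=0$, and $S$ is a polynomial other than a monomial. This is the KdV hierarchy with finitely many nonzero times. The first level at which $D(r)$ reaches a critical point is then always admissible, so only the simplicity of that point has to be checked.
\end{rmk}

\section{Two examples}

\begin{ex}[Weil--Petersson volumes]
Let
\[
\mathrm{Vol}_{g,n}(\ell_1,\dots,\ell_n)=\int_{\overline{\mathcal M}_{g,n}}\exp\Bigl(2\pi^2\kappa_1+\frac12\sum_a\ell_a^2\psi_a\Bigr),
\]
so that $\mathrm{Vol}_{g,n}=\mathrm{Vol}_{g,n}(0)$. By \cite{KMZ}, inserting $\exp(2\pi^2\kappa_1)$ amounts to taking $\sum t_kx^k=-x\,\rme^{-2\pi^2x}$. In view of Proposition \ref{graph} and \eqref{coeffs}, we get $\mathrm{Vol}_{g,n}(\ell)=\la\varphi_1,\dots,\varphi_n\ra_g$ for
\[
N=1,\qquad V=0,\qquad S(z)=\frac{\sin2\pi z-2\pi z\cos2\pi z}{4\pi^3},\qquad\varphi_a(z)=\frac{\sinh\ell_az}{\ell_a}.
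\]

We have $S'=z\sin(2\pi z)/\pi$, and at $z_*=\frac12$ we find $A=1/(4\pi^2)$ and $S''=-1$. To see that $r=A$ is admissible, put $w=2\pi z$ and $s=\sin w-w\cos w=\pi S/A$. On the lines $w=\pm\pi+\rmi y$ we have $|\operatorname{Re}s|=\pi\cosh y\ge\pi$. On the lines $|\operatorname{Im}w|=2$ we have $|s|\ge2\sinh2-\cosh2>\pi$. Hence $D(r)$ lies in the interior of this rectangle, whose closure contains no critical points but $w=0$ and $w=\pm\pi$. Since $s$ increases on $[0,\pi]$, the points $\pm z_*$ lie on the boundary of $D(r)$. Here $\nu=1/(2\pi)$ and $\chi=0$, and Theorem \ref{saddle} gives the following result.

\begin{thm}
For fixed $n\ge0$ and $\ell_1,\dots,\ell_n$, with $m=2g-2+n$, there is an asymptotic expansion
\[
\mathrm{Vol}_{g,n}(\ell)\sim(4\pi^2)^m\sum_{l\ge0}C_l\,\Gamma\bigl(m-l-\tfrac12\bigr),\qquad C_0=\frac2{(2\pi)^{5/2}}\prod_{a=1}^n\frac{\sinh(\ell_a/2)}{\ell_a/2},
\]
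with all $C_l$ given by \eqref{Cl}. In particular, Zograf's conjecture \eqref{zograf} holds.
\end{thm}

The last statement follows from $\Gamma(m-\frac12)=(m-1)!\,(2g)^{-1/2}(1+O(1/g))$. For $n=0$, the next term of \eqref{Cl} is $C_1/C_0=-\frac5{24}-\frac{17}{3\pi^2}$, so the correction in \eqref{zograf} is $\bigl(\frac7{12}-\frac{17}{6\pi^2}\bigr)g^{-1}+O(g^{-2})$.
\end{ex}

\begin{ex}[Gradient catastrophe]
Let $M$ be any semisimple generalized Frobenius manifold. Let $(v,\bq)$ vary continuously, with a uniform bound on $\bq$ as in Lemma \ref{conv}, near a point at which
\[
t_{1,1}=0,\qquad t_{1,2}\ne0,\qquad t_{i,1}\ne0\quad(i\ge2).
\]
Along a solution of the Principal Hierarchy $t_{i,1}$ is proportional to $1/\p_xu_i$, so this is a generic point of gradient catastrophe. Write $S_1=az^3+bz^5+\cdots$, where $a$ is small and $b$ stays away from zero.

\begin{thm}
Sufficiently near this point, and for $a\neq0$, the action $S_1$ has exactly one pair of small critical points $\pm z_*\ne0$, and the free energies of $M$ have the expansion \eqref{intro} with $A=S_1(z_*)$ and $C_l$ given by \eqref{Cl}. As $a\to0$,
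\[
z_*^2=-\frac{3a}{5b}\bigl(1+O(a)\bigr),\qquad A=\frac25\,az_*^3\bigl(1+O(a)\bigr),\qquad C_0=\frac{1+O(a)}{2\pi^{3/2}\sqrt{30}} .
\]
\end{thm}

\begin{proof}
Put $z=z_0w$ with $z_0^2=-3a/(5b)$. Then $S_1/(az_0^3)=w^3-\frac35w^5+O(a)$ uniformly for $|w|\le3$. The limiting polynomial has the critical points $0$ and $\pm1$, the latter simple with values $\pm\frac25$, and its modulus exceeds $11$ on $|w|=2$. So for small $a$ there is exactly one pair $\pm z_*$ of nonzero critical points with $|w|\le2$, and for $r=|S_1(z_*)|$ the set $D_1(r)$ lies in $|w|<2$.

The segment $[0,1]$ is a path of steepest descent of the modulus of the limiting polynomial, from $1$ to the triple zero $0$. It deforms to such a path from $z_*$ to $0$. Hence $\pm z_*$ lie on the boundary of $D_1(r)$.

As $a\to0$ we have $r\to0$, while the other actions and all kernels converge on fixed discs. So $r$ is admissible, and there are no critical points on the other boundaries. Theorem \ref{saddle} applies. Finally $S_1''(z_*)=-6az_*(1+O(a))$, so $\nu=z_*(1+O(a))/\sqrt{15}$. Since $\chi_1(z_*)=O(a)$, formula \eqref{C0} gives the value of $C_0$.
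\end{proof}

The limit of $C_0$ does not depend on $M$. It is the constant for the action $az^3+bz^5$, that is, for the Painlev\'e I equation.
\end{ex}

\section{Conclusion}

Theorem \ref{main} reduces the large genus behavior of a semisimple theory to the geometry of its actions. One enlarges the sets $D_i(r)$ until the first obstruction appears. If this is a simple critical point, Theorem \ref{saddle} gives the full expansion of the free energies. If it is a pole of a loop insertion, Theorem \ref{pole} gives that of the loop amplitudes.

The first obstruction may instead be a singularity of an action or of a kernel. This happens, for instance, when two charts of a global spectral curve meet. In that case we obtain for the free energies only the upper bound in Theorem \ref{main}. The instantons attached to closed cycles \cite{GM} belong to this case, and we have not treated them. Nor have we proved Borel summability, or the continuation of the Borel transform beyond its first singularity. The terms of \eqref{hookexp} with several large hooks are natural candidates for the multi-instanton sectors, and estimating them seems to be the next step.

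\end{document}
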